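\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\be}{{\rm be}}
\newcommand{\tr}[1]{[\![#1]\!]}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Exponential relaxation to Bose--Einstein equilibria]{Exponential Relaxation to Bose--Einstein Equilibria at All Temperatures for the Boltzmann--Nordheim Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the spatially homogeneous and isotropic Boltzmann--Nordheim equation for hard-sphere bosons. We first prove a linear inequality between the relative entropy and the entropy production, for densities with an exponential moment. Its constant does not degenerate at or below the critical temperature, and it requires no pointwise bound on the density. We then deduce that every initial measure with finite mass and energy has a conservative solution which converges to the Bose--Einstein equilibrium exponentially fast in total variation, condensate included. The rate depends only on the mass and the energy, and is uniform across the phase transition. To our knowledge, the best rate previously available for general data was $t^{-\gamma}$ with $\gamma<1/152$, due to Cai and Lu.
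\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we prove that an isotropic gas of hard-sphere bosons, described by the spatially homogeneous Boltzmann--Nordheim equation, relaxes to equilibrium exponentially fast. The initial datum is an arbitrary measure with finite mass and energy, and the temperature may lie above, at or below the critical one. In the last case the equilibrium contains a condensate, and the mass of the condensate converges exponentially as well.

Convergence in this generality was obtained by Cai and Lu \cite{CL19}, at a slow algebraic rate. In \cite[Remark 1.5]{CL19} they contrast their rate with the exponential one known for the classical Boltzmann equation, and name the condensation and the structure of the entropy production as likely obstacles. We overcome both. Our starting point is an idea introduced by Escobedo and Menegaki \cite{EM26} for the wave kinetic equation: where scale invariance destroys compactness, the collisions between comparable energies are already coercive.

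\subsection{Background on the kinetic theory of Bose gases}
The equation goes back to Nordheim \cite{Nor28} and to Uehling and Uhlenbeck \cite{UU33}. It differs from the Boltzmann equation by factors which favour transitions into occupied states, and it is the basic kinetic model for the formation of a Bose--Einstein condensate, see \cite{Spo10}. Bounded solutions can blow up, and a Dirac mass can form at zero energy in finite time \cite{EV15,Lu13}. A global theory therefore has to be set in a space of measures. For isotropic data such a theory was built by Lu \cite{Lu04,Lu05}.

\subsection{The homogeneous Boltzmann--Nordheim equation}
Let $f(t,x)$ be the occupation number at energy $x=|v|^2/2$, $v\in\mathbb R^3$. In suitable units the equation for hard spheres is
\begin{equation}\label{eq:BN}
\begin{split}
&\partial_tf(x)=\frac1{\sqrt x}\iint_{y,z,x_*>0}w\,\big[f_yf_z(1+f)(1+f_*)-ff_*(1+f_y)(1+f_z)\big]\dd y\dd z,\\
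&x_*=y+z-x,\qquad w=\min\big(\sqrt x,\sqrt{x_*},\sqrt y,\sqrt z\big),
\end{split}
\end{equation}
where $f,f_*,f_y,f_z$ are the values of $f$ at $x,x_*,y,z$. We identify $f$ with the measure $F=f\sqrt x\dd x$ on $[0,\infty)$. Its mass and energy are $N(F)=\int\dd F$ and $E(F)=\int x\dd F$.

For a test function $\chi$ put $\Delta\chi=\chi(x)+\chi(x_*)-\chi(y)-\chi(z)$ and
\[
\mathcal K[\chi](x,y,z)=\frac{w\,\Delta\chi}{\sqrt{xyz}}\,1_{x_*>0},\qquad
\mathcal J[\chi](y,z)=\frac12\int_0^{y+z}\mathcal K[\chi](x,y,z)\sqrt x\dd x .
\]
If $\chi\in C^2_b([0,\infty))$, then $\mathcal K[\chi]$ and $\mathcal J[\chi]/(1+\sqrt y+\sqrt z)$ extend to bounded continuous functions on $[0,\infty)^3$ and $[0,\infty)^2$, see \cite[Remark 1.3]{CL19}. As in \cite{Lu04,CL19}, a \emph{conservative solution} is a family of nonnegative measures $(F_t)_{t\ge0}$ with constant mass and energy such that, for all these $\chi$, the function $t\mapsto\int\chi\dd F_t$ is $C^1$ and
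\begin{equation}\label{eq:weak}
\frac{\rm d}{{\rm d}t}\int\chi\dd F_t=\iint\mathcal J[\chi]\dd F_t^{\otimes2}+\iiint\mathcal K[\chi]\dd F_t^{\otimes3}.
\end{equation}

Given $N,E>0$, there is exactly one equilibrium with that mass and energy \cite{Lu04}, namely
\[
F_\be=\frac{\sqrt x\dd x}{e^{\beta_\be x+\mu_\be}-1}+N_c\,\delta_0,\qquad \beta_\be>0,\quad\mu_\be\ge0,\quad N_c\ge0,\quad \mu_\be N_c=0 .
\]
Its parameters depend continuously on $(N,E)$. The ratio $T/T_c$ of the kinetic temperature to the critical one is a numerical multiple of $E/N^{5/3}$, and $N_c=N\big(1-(T/T_c)^{3/5}\big)_+$.

\subsection{The setting}
Write a measure as $F=f\sqrt x\dd x+F^s$, with $F^s$ singular. Its entropy and its relative entropy are
\[
S(F)=\int_0^\infty s(f)\sqrt x\dd x,\qquad H(F)=S(F_\be)-S(F),
\]
where $s(f)=(1+f)\log(1+f)-f\log f$ and $F_\be$ has the mass and energy of $F$. With $\Gamma(u,v)=(u-v)\log(u/v)$, the entropy production of a positive density is
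\begin{equation}\label{eq:D}
D(f)=\frac14\int wG\dd\sigma,\qquad G=\Gamma\big(ff_*(1+f_y)(1+f_z),\,f_yf_z(1+f)(1+f_*)\big).
\end{equation}
Here ${\rm d}\sigma={\rm d}x\dd y\dd z$ on the set of \emph{collisions}, that is, of positive quadruples with $x+x_*=y+z$. Any three of the four energies can serve as coordinates, with Jacobian one. Formally, $\frac{\rm d}{{\rm d}t}H=-D$ along \eqref{eq:BN}.

\subsection{Main results}
We begin with the functional inequality.

\begin{theorem}[Entropy production inequality]\label{th:EEP}
For all $a,A>0$ there is $\lambda=\lambda(a,A)>0$ with the following property. If $f>0$ and $F=f\sqrt x\dd x$ satisfies
\begin{equation}\label{eq:class}
E(F)\ge\frac1A,\qquad\int e^{a\sqrt x}\dd F\le A,
\end{equation}
then $D(f)\ge\lambda H(f)$.
\end{theorem}

\begin{remark}
No regularity and no quantitative upper or lower bound on $f$ is assumed. In particular $f$ may be arbitrarily close to a state with a condensate. The moment in \eqref{eq:class} is exponential in $|v|$, and the dynamics creates it (Proposition \ref{prop:moments}).
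\end{remark}

Our main result on the evolution is the following.

\begin{theorem}[Exponential relaxation]\label{th:main}
Let $F_0$ be a nonnegative measure on $[0,\infty)$ with mass $N\in(0,\infty)$ and energy $E\in(0,\infty)$. There is a conservative solution $(F_t)_{t\geq 0}$ with initial datum $F_0$ such that, for all $t\ge0$,
\[
H(F_t)\le Ce^{-\lambda t},\qquad\int_{[0,\infty)}(1+x)\dd|F_t-F_\be|\le Ce^{-\lambda t/10}.
\]
The constants $C,\lambda>0$ depend only on $(N,E)$. They can be chosen uniformly on every compact subset of $(0,\infty)^2$, including those which meet the critical curve $T=T_c$.
\end{theorem}

The time needed to build up the condensate is therefore at most logarithmic in the distance to the transition.

\begin{corollary}\label{cor:cond}
For these solutions $|F_t(\{0\})-N_c|\le Ce^{-\lambda t/10}$. If $T<T_c$, then $F_t(\{0\})\ge N_c/2$ as soon as $t\ge10\lambda^{-1}\log(2C/N_c)$.
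\end{corollary}

\begin{remark}[On the scope of Theorem \ref{th:main}]
Uniqueness of conservative solutions is an open problem. As in \cite{CL19,CL25}, the rate is proved for solutions obtained by approximation; here it holds for every limit point of the scheme of Section \ref{sec:trunc}. The constant $\lambda$ is not explicit, because Lemmas \ref{lem:local} and \ref{lem:rigid} use compactness. No faster than exponential decay can hold in general: by Lemma \ref{lem:atom}, $F_t(\{0\})\ge e^{-\sqrt{NE}\,t}F_0(\{0\})$, also when $N_c=0$.
\end{remark}

\subsection{Difficulties and strategy of the proof}
We work with the unknown
\[
\vp=s'(f)=\log(1+1/f),\qquad f=\frac1{e^\vp-1}.
\]
Equilibria correspond to affine functions $\vp$, and $G$ measures the defect $\Delta\vp$.

The main difficulty lies at low energies when $T\le T_c$. There $F_\be$ has the Rayleigh--Jeans singularity $f\approx1/(\beta_\be x)$, the cubic terms dominate, and \eqref{eq:BN} reduces to the wave kinetic equation. Its linearisation commutes with dilations, so that the integral part is not compact \cite[Proposition 2.2]{EM26}. Moreover, the nonlinear problem is not a perturbation of the linear one. A mass of order one placed at energy $\rho$ costs a relative entropy of order $\rho$ only. Hence $f$ can be very far from equilibrium at low energies, however small $H$ is.

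\subsubsection{Strategy of the proof}
Escobedo and Menegaki meet the same scale invariant operator at \emph{high} frequencies. They keep only the collisions $(x,x_*,y,z)=(x,\gamma x,\alpha x,\alpha'x)$, $\gamma=\alpha+\alpha'-1$, with bounded ratios. The resulting Dirichlet form is coercive in $L^2(x^{-3/2}{\rm d}x)$, because the Mellin symbol $1+\gamma^s-\alpha^s-\alpha'^s$ does not degenerate on the line $\operatorname{Re}s=1/4$, see \cite[Proposition 4.3]{EM26}. This line passes strictly between the exponents $s=0$ and $s=1$ of the collision invariants. We use this mechanism at low energies, one dyadic scale at a time, and in this form it survives the nonlinearity.

It suffices to find \emph{some} equilibrium $\ell(x)=\beta x+\mu$, $\mu\ge0$, relative to which $f$ has entropy $O(D)$. We may assume that $D$ is small. Then:
\begin{itemize}
\item On a fixed compact interval, $\vp$ is close to an affine function (Lemma \ref{lem:rigid}).
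\item The high energies are controlled by means of the exponential moment (Proposition \ref{prop:high}).
\item Going down in energy, we fit an affine function to $\vp$ on each dyadic window. We keep the slope of the first fit and the intercept of the last. The errors are then summable, with geometric weights whose exponents $3/4$ and $1/4$ are the distances from $1/4$ to the two invariants (Proposition \ref{prop:scales}).
\item The descent stops at a scale $\delta$. Either $\mu\sim\delta$, and the entropy below $\delta$ is controlled by collisions with energies of size $\delta$ (Proposition \ref{prop:middle}). Or we can take $\mu=0$ and $\delta^{3/2}\sim D$. In that case an excess of particles below $\delta$ would have to propagate up to the scale $\delta$, where there is none (Proposition \ref{prop:low}).
\end{itemize}
The entropy does not distinguish a condensate from mass at very small positive energies. To finish the proof of Theorem \ref{th:main} we show that the mass in $(0,\rho]$ is $O(\sqrt\rho\,|\log\rho|)$ on average in time (Lemma \ref{lem:atom}).

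\subsubsection{Relation to previous results}
Lu \cite{Lu05} proved weak convergence to $F_\be$. The closest result to ours is \cite[Theorem 1.4]{CL19}. For hard spheres and any $\theta<1/19$, it provides a conservative solution with
\[
H(F_t)\le C(1+t)^{-\theta},\qquad\int(1+x)\dd|F_t-F_\be|\le C(1+t)^{-\theta/8}.
\]
That theorem also covers some kernels which degenerate at low momentum transfer, and which we do not consider. The class of kernels was enlarged by Cai and Lu \cite{CL25} and recently by Luo and Liu \cite{LL26}, on the basis of a relaxation estimate with the same exponent $\theta$. The proof of our Lemma \ref{lem:atom} rests on the device of \cite{LL26}, which is to follow the logarithm of an exponential test function, and on the positivity of the cubic term on convex functions \cite{Lu13,EV15}. Perturbative results near equilibria with $\mu_\be>0$, without isotropy, can be found in \cite{OW22}.

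For the classical Boltzmann equation, a linear inequality between $D$ and $H$ was conjectured by Cercignani. For hard spheres it fails even under bounds on all polynomial moments \cite{BC99}. Villani \cite{Vil03} proved almost linear inequalities, and the method of \cite{CL19} relies on his work. We refer to \cite{Vil03,DMV11} for this circle of questions, including the role of stronger decay assumptions, and to \cite{Bor23} for fermions. Classical exponential relaxation is obtained in \cite{Mou06} by switching to the linearised equation at large times. For the reason explained above, that step is not available for bosons when $T\le T_c$.

\subsection{Organisation of the article}
Section \ref{sec:prop} collects the properties of $H$ and $D$ that involve a single scale. In Section \ref{sec:trunc} we construct solutions by truncation and prove the creation of exponential moments. Theorem \ref{th:EEP} is proved in Section \ref{sec:EEP}, and Theorem \ref{th:main} in Section \ref{sec:conv}.

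\subsection{Notation}
We write $X\lesssim Y$ for $X\le CY$. In Sections \ref{sec:prop} and \ref{sec:EEP} the constant may depend on $a$ and $A$. In Sections \ref{sec:trunc} and \ref{sec:conv} it may depend on $(N,E)$, locally uniformly. Other dependences are shown by subscripts. We set
\[
\tr t=\min(|t|,1),
\]
which is subadditive in $t$. The Lebesgue measure of $X$ is $|X|$, and $\int_{I^4}\cdots\dd\sigma$ is the integral over the collisions whose four energies lie in $I$.

For $0<\eps\le1/2$ let $I_\eps=[\eps,1/\eps]$, and let $I_0=(0,\infty)$. We put $D_\eps(f)=\frac14\int_{I_\eps^4}wG\dd\sigma$. Finally, $\mathcal A_\eps=\mathcal A_\eps(a,A)$ is the set of densities which are positive on $I_\eps$, vanish elsewhere, and satisfy \eqref{eq:class}.

\section{Properties of the entropy and of the entropy production}\label{sec:prop}

\subsection{Pointwise estimates}
Let $\ell(x)=\beta x+\mu$ with $\beta>0$, $\mu\ge0$, and let $f_\ell=1/(e^\ell-1)$. The density of entropy relative to $f_\ell$ is $h=s(f_\ell)-s(f)+\ell(f-f_\ell)\ge0$. Since $s(f)=\log(1+f)+f\vp$, we have
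\begin{equation}\label{eq:h}
h=f(\ell-\vp)+\log\frac{1-e^{-\vp}}{1-e^{-\ell}}=\int_\ell^\vp\frac{p-\ell}{4\sinh^2(p/2)}\dd p .
\end{equation}
For every measure $F$ with finite positive mass and energy,
\begin{equation}\label{eq:var}
H(F)\le\int_0^\infty h\sqrt x\dd x+\int\ell\dd F^s,\qquad\text{with equality if }\ell=\beta_\be x+\mu_\be .
\end{equation}
Indeed, the right-hand side equals $\beta E+\mu N-S(F)+\int\log(1+f_\ell)\sqrt x\dd x$. It therefore exceeds $H(F)$ by its own value at $F_\be$. This value is nonnegative, and it vanishes for $\ell=\beta_\be x+\mu_\be$ because $\mu_\be N_c=0$. The choice $\ell=1+x$ gives
\begin{equation}\label{eq:Hbound}
0\le H(F)\le N+E+C
\end{equation}
with a numerical constant $C$.

\begin{lemma}\label{lem:point}
On every collision at which $f$ is positive,
\begin{equation}\label{eq:G1}
G\ge\frac{e^{-\vp_y-\vp_z}}2\,\frac{\tr{\Delta\vp}^2}{\tr\vp\,\tr{\vp_*}\,\tr{\vp_y}\,\tr{\vp_z}}.
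\end{equation}
Let $L\ge1$. If $0<r\le1$ and $\vp_*,\vp_y,\vp_z\le Lr$, then
\begin{equation}\label{eq:G2}
G\gtrsim_L\frac{\tr{\Delta\vp}^2}{r^3\tr\vp}\gtrsim_L\frac{\tr{\Delta\vp/r}^2}{r^2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:h1}
h\le\ell f+\log\frac{2\tr\vp}{\tr\ell},\qquad\text{and}\qquad h\lesssim_L\frac{\tr{\vp-\ell}^2}{\tr\vp\,\tr\ell}\quad\text{where }\ell\le L .
\end{equation}
\end{lemma}

\begin{proof}
We use that $\tr t/2\le1-e^{-t}\le\tr t$ for $t\ge0$. With $m=\min(\vp+\vp_*,\vp_y+\vp_z)$,
\[
G=(1+f)(1+f_*)(1+f_y)(1+f_z)\,e^{-m}\big(1-e^{-|\Delta\vp|}\big)|\Delta\vp| .
\]
Since $1+f=(1-e^{-\vp})^{-1}$, this gives \eqref{eq:G1} and the first inequality in \eqref{eq:G2}. The second follows from $\tr\vp\le\tr{\Delta\vp}+2Lr$.

The first bound in \eqref{eq:h1} is read off from \eqref{eq:h}. The integral in \eqref{eq:h} is at most $(\vp-\ell)^2/(\vp\ell)$, which gives the second bound if $\vp\le\ell+1$. If $\vp>\ell+1$, then $h\le-\log(1-e^{-\ell})\le2/\tr\ell$.
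\end{proof}

\subsection{A truncated Poincar\'e inequality on one interval}

\begin{lemma}\label{lem:local}
For every compact interval $I\subset(0,\infty)$ there are $\eta_I,C_I>0$ with the following property. Let $\psi:I\to\mathbb R$ be measurable with $\int_I\tr\psi^2\le\eta_I$, and put
\[
Q_I(\psi)=\int_{I^4}\tr{\Delta\psi}^2\,1_{|\psi_*|,|\psi_y|,|\psi_z|\le1}\dd\sigma .
\]
Then there is an affine function $m$ such that
\[
\int_I\tr{\psi-m}^2\le C_I\,Q_I(\psi),\qquad\sup_I|m|^2\le C_I\int_I\tr\psi^2 .
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2(I)$ onto the affine functions. We first show, by the classical argument of Carleman and Grad, that
\begin{equation}\label{eq:lin}
\|u-\Pi u\|^2_{L^2(I)}\lesssim_I\int_{I^4}|\Delta u|^2\dd\sigma,\qquad u\in L^2(I).
\end{equation}
Expanding the square, the right-hand side equals $4\int_I\nu u^2+\langle Tu,u\rangle$, where
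\begin{equation}\label{eq:nu}
\nu(x)=\big|\{(y,z)\in I^2:\ x_*\in I\}\big|\ge|I|^2/2
\end{equation}
and $T$ has a bounded kernel, hence is compact. By Weyl's theorem the form is coercive on the orthogonal complement of its null space. A null vector satisfies $u(x)+u(x+s+t)=u(x+s)+u(x+t)$ almost everywhere. Mollifying and applying $\partial_s\partial_t$ shows that it is affine. This proves \eqref{eq:lin}.

Now let $X=\{|\psi|>1\}$ and $X'=\{|\psi|>1/6\}$, so that $|X'|\le36\eta_I$. For $x\in X$, the pairs $(y,z)$ with $x_*,y,z\in I\setminus X'$ have measure at least $|I|^2/2-3|I||X'|\ge|I|^2/4$, if $\eta_I$ is small. For these pairs $|\Delta\psi|\ge1/2$. Hence $|X|\lesssim_IQ_I(\psi)$.

Put $u=\psi1_{I\setminus X}$, so that $|\Delta u|\le4$. On the collisions which avoid $X$ we have $|\Delta u|\le4\tr{\Delta\psi}$, and the other collisions have measure at most $4|I|^2|X|$. Thus $\int_{I^4}|\Delta u|^2\dd\sigma\lesssim_IQ_I(\psi)$. We take $m=\Pi u$. Then $\int_I\tr{\psi-m}^2\le|X|+\|u-m\|_{L^2}^2$ and $\|m\|_{L^2}^2\le\int_I\tr\psi^2$, and both claims follow.
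\end{proof}

\subsection{Densities with small entropy production}
There are $0<p<q$ and $\kappa>0$, depending only on $a$ and $A$, such that every measure satisfying \eqref{eq:class} has
\begin{equation}\label{eq:bulk}
F([p,q])\ge\kappa .
\end{equation}
Indeed, the energy outside $[p,q]$ is at most $Ap+A\sup_{x\ge q}xe^{-a\sqrt x}$, which can be made smaller than $1/(2A)$. The next lemma is a variant of the usual compactness argument for vanishing entropy production, cf.\ \cite{Lio94}.

\begin{lemma}\label{lem:rigid}
There is $B=B(a,A)\ge1$ with the following property. Given $R>1$ and $\eta>0$, if $f\in\mathcal A_\eps$ and $D_\eps(f)+\eps$ is small enough in terms of $a,A,R,\eta$, then
\[
\int_1^R\tr{\vp(x)-\beta x-\mu}^2\dd x\le\eta\qquad\text{for some }\beta\in[1/B,B],\ \mu\in[0,B].
\]
\end{lemma}

\begin{proof}
Let $f_n\in\mathcal A_{\eps_n}$ with $D_{\eps_n}(f_n)+\eps_n\to0$. It suffices to show that a subsequence of $\vp_n$ converges locally in measure to an affine function with the stated bounds. Put $u_n=(f_n/(1+f_n))^{1/2}\in[0,1)$. Since $\Gamma(u,v)\ge4(\sqrt u-\sqrt v)^2$, for each compact interval $I\subset(0,\infty)$,
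\begin{equation}\label{eq:hell}
\int_{I^4}(1+f_n(x))(1+f_n(x_*))\,\big(u_n(x)u_n(x_*)-u_n(y)u_n(z)\big)^2\dd\sigma\to0 .
\end{equation}
We may assume that $u_n\rightharpoonup u$ weakly-$*$ in $L^\infty$.

\emph{Step 1: no concentration in $[p,q]$.} Suppose that, for some $\tau<1$ and all large $n$, the set $Y_n=\{y\in[p/2,p]:u_n(y)\le\tau\}$ has measure at least $p/4$. Let $X_n=\{x\in[p,q]:u_n(x)^2\ge(1+\tau)/2\}$. Restricting \eqref{eq:hell} to $x,x_*\in X_n$ and $y\in Y_n$ gives
\begin{equation}\label{eq:noconc}
\int_{X_n}f_n\dd x\to0 .
\end{equation}
If $u=0$, then $u_n\to0$ in $L^1_{\rm loc}$, so this applies with $\tau=1/2$. As $f_n\le4u_n^2$ on $[p,q]\setminus X_n$, we get a contradiction with \eqref{eq:bulk}. Hence $u\ne0$.

\emph{Step 2: identification of the limit.} Choose $0\le\zeta\in C_c((0,\infty))$ with $\int\zeta u>0$. Average the difference in \eqref{eq:hell} over $y$ in the middle third of $[0,x+x_*]$, and integrate it against $\zeta(x_*)$. This gives $u_n\int\zeta u_n-V_n\to0$ in $L^2_{\rm loc}$, where
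\[
V_n(x)=\iint_{z/2\le y\le2z}\frac{3\zeta(y+z-x)}{y+z}\,u_n(y)u_n(z)\dd y\dd z .
\]
Since $u_n\otimes u_n\rightharpoonup u\otimes u$, the $V_n$ converge boundedly and pointwise to a continuous function. So $u_n\to u$ in $L^2_{\rm loc}$, the limit $u$ is continuous, and $uu_*=u_yu_z$ on all collisions.

In particular $u(x)u(x_*)=u(\frac{x+x_*}2)^2$. If $u(x_0)>0$, then $u>0$ on $(0,2x_0)$, and by iteration everywhere. Thus $u^2=e^{-\ell}$ with $\ell=\beta x+\mu$. Since $u\le1$, we have $\beta,\mu\ge0$. By Fatou's lemma $\int e^{-\ell}\sqrt x\dd x\le A$, so that $\beta>0$ and $e^{-\mu}\beta^{-3/2}\lesssim1$.

Step 1 now applies with any $\tau\in(u(p/2),1)$. By \eqref{eq:bulk}, \eqref{eq:noconc} and bounded convergence, $\int_p^qf_\ell\sqrt x\dd x\ge\kappa$. Hence $\beta p+\mu\lesssim1$, and then $\beta\gtrsim1$.
\end{proof}

\section{The truncated equation}\label{sec:trunc}

Let $F_0$ be as in Theorem \ref{th:main}. Restrict it to $[0,1/(2\eps)]$, convolve with the uniform probability measure on $[\eps,2\eps]$, and add $\eps e^{-x}1_{I_\eps}\sqrt x\dd x$. The result $F_0^\eps$ has a density $f_0^\eps$ supported in $I_\eps$, and bounded there above and below by positive constants. As $\eps\to0$, $F_0^\eps\to F_0$ narrowly, and the mass and energy converge.

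The \emph{truncated equation} is \eqref{eq:BN} with only the collisions in $I_\eps^4$ retained. It is an ordinary differential equation in $L^\infty(I_\eps)$ with a polynomial right-hand side, and it conserves mass and energy. The loss term is $f$ times a bounded function, so the solution keeps a positive lower bound on compact time intervals. Since the quartic terms cancel,
\[
\partial_tf\le C_\eps\iint f_yf_z(1+f+f_*)\dd y\dd z\le C_\eps'\big(1+2\|f\|_\infty\big).
\]
Hence the solution $f_t^\eps$ with datum $f_0^\eps$ is global. The usual symmetrisation is justified by these bounds and gives
\begin{equation}\label{eq:Hthm}
\frac{\rm d}{{\rm d}t}H(f_t^\eps)=-D_\eps(f_t^\eps).
\end{equation}
It also gives \eqref{eq:weak} for $F_t^\eps=f_t^\eps\sqrt x\dd x$ and every continuous $\chi$, with the factor $1_{x,x_*\in I_\eps}$ inserted in $\mathcal K$ and in the integrand of $\mathcal J$. We call the resulting functions $\mathcal K_\eps$ and $\mathcal J_\eps$.

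\subsection{Convex test functions}
The following identity is known \cite{Lu13,EV15}.

\begin{lemma}\label{lem:convex}
Let $\mathcal K^s[\chi]$ be the average of $\mathcal K[\chi]$ over the permutations of its three arguments. If $0\le x\le y\le z$ and $y>0$, then
\begin{equation}\label{eq:Ks}
\begin{split}
3\sqrt{yz}\,\mathcal K^s[\chi]={}&\big[\chi(z+y-x)+\chi(z-y+x)-2\chi(z)\big]\\
&+\theta\big[\chi(z)+\chi(x+y-z)-\chi(x)-\chi(y)\big],
\end{split}
\end{equation}
where $\theta=((x+y-z)/x)^{1/2}\le1$ if $x+y>z$, and the second line is absent otherwise. If $\chi$ is convex, both brackets are nonnegative. In that case also $\mathcal K_\eps[\chi]\le\mathcal K[\chi]$ and $\mathcal J_\eps[\chi]\le\mathcal J[\chi]$ for $y,z\in I_\eps$.
\end{lemma}

\begin{proof}
In $\mathcal K[\chi](x,y,z)$ and $\mathcal K[\chi](y,x,z)$ the smallest of the four energies is $x$, and the sum of these two terms produces the first bracket. In $\mathcal K[\chi](z,x,y)$ the smallest energy is $x+y-z$, which produces the second. Finally, if a collision with $y,z\in I_\eps$ is discarded, then $y$ and $z$ lie between $x$ and $x_*$. For convex $\chi$ this implies $\Delta\chi\ge0$.
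\end{proof}

\subsection{Creation of exponential moments}
For the classical Boltzmann equation this property is well known. As in \cite{ACGM13}, we use a weight whose exponent grows linearly in time.

\begin{proposition}\label{prop:moments}
Let a solution of the truncated equation have mass $N$ and energy $E$. There is $a\in(0,N/2]$, independent of $\eps$ and locally uniform in $(N,E)$, such that
\[
\int e^{\alpha(t)\sqrt x}\dd F_t^\eps\le2e^{26}N\quad\text{for all }t\ge0,\qquad\text{where }\alpha(t)=\min(Nt/2,a).
\]
\end{proposition}

\begin{proof}
Let $\chi(x)=\cosh(\alpha\sqrt x)$, $Z=\int\chi\dd F_t^\eps$ and $Z_1=\int\sqrt x\,\chi\dd F_t^\eps$. The function $\chi$ is a power series in $x$ with nonnegative coefficients, so $\chi''$ is nonnegative and nondecreasing. Also $\chi''\le\alpha^2\chi/(4x)$ and $\partial_\alpha\chi\le\sqrt x\,\chi$. By Lemma \ref{lem:convex}, we may ignore the truncation in an upper bound for $Z'$.

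For $y\le z$, a direct computation gives
\[
\mathcal J[\chi]=\frac1{\sqrt{yz}}\int_0^{y+z}w\chi(x)\dd x-\frac{z+y/3}{2\sqrt z}\big(\chi(y)+\chi(z)\big).
\]
The last term contributes at most $-NZ_1$ to $Z'$. Since $w\le\sqrt y$ and $\sqrt{y+z}\le\sqrt z+\sqrt y/2$, the first term is at most $3\alpha^{-1}e^{\alpha\sqrt z}e^{\alpha\sqrt y/2}$. From $e^{t}\le1+te^{t}$ and the Cauchy--Schwarz inequality,
\[
\int e^{\alpha\sqrt y/2}\dd F_t^\eps\le N+\alpha\sqrt{EZ}.
\]
So the first term contributes at most $12\alpha^{-1}Z(N+\alpha\sqrt{EZ})$.

Each bracket that occurs in \eqref{eq:Ks} is at most $y^2\chi''(y+z)$. Using $\chi(y+z)\le2\chi(y)\chi(z)$, we get $\mathcal K^s[\chi]\le\frac13\alpha^2\chi(y)\chi(z)$ for $x\le y\le z$. The cubic term is thus at most $2\alpha^2NZ^2$.

Finally $\alpha'\le N/2$, and by Jensen's inequality $\alpha Z_1\ge\int\chi\log\chi\dd F_t^\eps\ge Z\log(Z/N)$. Altogether, for $t>0$,
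\[
\alpha Z'\le-\tfrac12NZ\log(Z/N)+12NZ+12\alpha\sqrt E\,Z^{3/2}+2\alpha^3NZ^2 .
\]
If $a$ is small, the right-hand side is negative when $Z=e^{26}N$. Since $Z(0)=N$, this level is never reached.
\end{proof}

\subsection{Removing the truncation}

\begin{proposition}\label{prop:limit}
Every sequence $\eps\to0$ has a subsequence along which $F_t^\eps$ converges narrowly for all $t\ge0$. Every such limit is a conservative solution with initial datum $F_0$.
\end{proposition}

\begin{proof}
Fix $\chi\in C_b^2$, and let the constants depend on $\chi$. We claim that the discarded collisions contribute $O(\sqrt\eps)$ to the right-hand side of \eqref{eq:weak}. Recall that $y,z\in I_\eps$ on the support of $F_t^\eps$.

If $x$ or $x_*$ exceeds $1/\eps$, then $\max(y,z)>1/(2\eps)$. We have $|\mathcal K|\lesssim1$ and $\int|\mathcal K|\sqrt x\dd x\lesssim\sqrt y+\sqrt z$, so the claim for these collisions follows from the energy bound. The part of $\mathcal J$ with $\min(x,x_*)<\eps$ is $O(\eps^{3/2}/\sqrt{yz})=O(\sqrt\eps)$. In the cubic term there remains the case $x_*<\eps$. Then $0\le x-y\le z$ and $0\le x-z\le y$, so that $|\Delta\chi|\lesssim\min(1,yz)$ and
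\[
|\mathcal K|\lesssim\sqrt\eps\,(yz)^{-3/4}\min(1,yz)\le\sqrt\eps .
\]
This proves the claim.

The functions $t\mapsto\int\chi\dd F_t^\eps$ are thus uniformly Lipschitz, and the measures are tight because their energy is bounded. The Arzel\`a--Ascoli theorem yields the subsequence. The continuity and growth properties of $\mathcal J$ and $\mathcal K$ allow us to pass to the limit in the time-integrated form of \eqref{eq:weak}. The right-hand side of \eqref{eq:weak} is continuous in $t$, so the equation holds as stated. Mass is preserved under narrow convergence. For $t>0$ so is the energy, by Proposition \ref{prop:moments}.
\end{proof}

\section{The entropy production inequality}\label{sec:EEP}

We prove the following statement, whose case $\eps=0$ is Theorem \ref{th:EEP}.

\begin{theorem}\label{th:EEPeps}
There is $\lambda=\lambda(a,A)>0$ such that $\lambda H(f)\le D_\eps(f)+\eps$ for all $\eps\in[0,1/2]$ and $f\in\mathcal A_\eps$.
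\end{theorem}

Throughout the section $f\in\mathcal A_\eps$, the constant $B$ is that of Lemma \ref{lem:rigid}, and $d$ is a positive number with
\[
d\ge D_\eps(f)+\eps .
\]
By ``$d$ small'' we mean small in terms of $a$ and $A$. When $\eps=0$ we read $1/\eps=\infty$.

\subsection{The high energies}

\begin{proposition}[High energy estimate]\label{prop:high}
There is $R=R(a,A)\ge6$ with the following property. Let $\ell=\beta x+\mu$ with $\frac1{2B}\le\beta\le2B$ and $0\le\mu\le3B$. Suppose that $\eps\le1/R$ and that $Y=\{x\in[1,2]:|\vp-\ell|\le1\}$ has measure at least $1/2$. Then
\[
\int_R^{1/\eps}h\sqrt x\dd x\lesssim d+\int_1^Rh\sqrt x\dd x .
\]
\end{proposition}

\begin{proof}
In this proof the constants do not depend on $R$, which is taken large. Put
\[
g=e^{-\vp},\quad M=e^{-\ell},\quad u=g/M,\quad k=(\sqrt g-\sqrt M)^2,\quad\Theta(u)=u\log u-u+1 .
\]
By \eqref{eq:h}, $h=(1+f)\big[M\Theta(u)+(1-M)\Theta\big(\frac{1-g}{1-M}\big)\big]$. We have $(\sqrt u-1)^2\le\Theta(u)\le(u-1)^2$ and $(g-M)^2\le4k$, while $1-M\gtrsim1$ for $x\ge1$. Hence
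\begin{equation}\label{eq:hk}
k\le h\lesssim(1+f)M\Theta(u)\qquad\text{for }x\ge1 .
\end{equation}

Consider the collisions with $x\in[R,1/\eps]$, $x_*\in Y$ and $y\in[x/3,2x/3]$. For them $z\in[x/3,x]$, $w\ge1$ and $g_*,M_*\gtrsim1$. Put $v=u_yu_z/u_*$. Since $MM_*=M_yM_z$,
\begin{equation}\label{eq:Ghigh}
G\ge(1+f)\,\Gamma(gg_*,g_yg_z)\gtrsim(1+f)M\,\Gamma(u,v).
\end{equation}
Let $P=e^{a\sqrt x/4}\ge2$. We claim that
\begin{equation}\label{eq:Theta}
\Theta(u)\lesssim\sqrt x\,\Gamma(u,v)+xP(\sqrt v-1)^2,
\end{equation}
and that the last term can be dropped if $u>4$ and $u\ge Pv$. If $u\le4$, then $\Theta(u)\le9(\sqrt u-1)^2\lesssim\Gamma(u,v)+(\sqrt v-1)^2$. If $u>4$, then $\Theta(u)\le u\log u\lesssim ux$, because $u\le e^\ell$. There are three subcases. If $u\ge Pv$, then $\Gamma(u,v)\ge au\sqrt x/8$. If $v\le2$, then $\Gamma(u,v)\ge\frac14u\log u$. Otherwise $ux\le xPv\lesssim xP(\sqrt v-1)^2$. This proves the claim.

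Suppose that $f(x)\le1$. We have
\[
M(\sqrt v-1)^2=\Big(\sqrt{g_yg_z/g_*}-\sqrt{M_yM_z/M_*}\Big)^2\lesssim\Xi:=g_zk_y+M_yk_z+M_yM_zk_* .
\]
So \eqref{eq:hk}--\eqref{eq:Theta} give $h\lesssim\sqrt x\,G+xP\,\Xi$ for all the collisions considered.

Suppose that $f(x)>1$. Then $g>1/2$ and $u>4$. The condition $u\ge Pv$ reads $gg_*\ge Pg_yg_z$, and it holds whenever $Pg_y$ is below a fixed constant. Since $\int_{x/3}^{2x/3}g\dd y\le Ae^{-a\sqrt{x/3}}$, Chebyshev's inequality shows that this is so for at least half of the $y\in[x/3,2x/3]$. For these $y$ we get $h\lesssim\sqrt x\,G$.

In both cases, averaging over $x_*$ and $y$ gives
\[
\sqrt x\,h(x)\lesssim\int_Y\int_{x/3}^{2x/3}\big(wG+\sqrt x\,P\,\Xi\big)\dd y\dd x_* .
\]
Let $\Psi(z)=\sqrt z\,e^{a\sqrt z/2}$. Then $\sqrt x\,P\lesssim\min(\Psi(y),\Psi(z))$. We integrate in $x$, using $(x_*,y,z)$ as coordinates in the last term, and find
\[
\int_R^{1/\eps}h\sqrt x\dd x\lesssim d+\gamma_R\int_1^{1/\eps}k\dd x,\qquad\gamma_R=\int_{R/3}^\infty(g+M)\Psi\dd z .
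\]
By \eqref{eq:class} and $g\le f$, we have $\gamma_R\to0$ as $R\to\infty$, uniformly in $f$ and $\ell$. Since $k\le h$ and $\int h\sqrt x\dd x<\infty$, the part $x\ge R$ of the last term is absorbed by the left-hand side.
\end{proof}

From now on $R$ is fixed.

\subsection{Coercivity across the scales}
Let $r_j=2^{-j}$ and $U_j=[r_j,4r_j]$ for $j\ge0$. For an affine function $\ell$ we define
\[
\mathcal E_j(\ell)=\frac1{r_j}\int_{U_j}\tr{(\vp-\ell)/r_j}^2\dd x .
\]
For $0<x\le4r_j$ let $T_j(x)=\{(y,z):x_*,y,z\in U_j\}$. This set has measure at least $2r_j^2$. Indeed, for $x\le r_j$ it contains the triangle $y,z\ge r_j$, $y+z\le4r_j$, and for $x\in U_j$ we have \eqref{eq:nu}. For any function $k\ge0$,
\begin{equation}\label{eq:count1}
\iint_{T_j(x)}(k_*+k_y+k_z)\dd y\dd z\le9r_j\int_{U_j}k .
\end{equation}
In particular, if $X\subset U_j$ and $|X|\le r_j/9$, then
\begin{equation}\label{eq:count2}
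\big|\{(y,z)\in T_j(x):\ x_*,y,z\notin X\}\big|\ge r_j^2 .
\end{equation}
The next proposition is the nonlinear counterpart of \cite[Proposition 4.3]{EM26}.

\begin{proposition}[One equilibrium for all scales above $\delta$]\label{prop:scales}
If $d$ is small, there are $\ell=\beta x+\mu$ and an integer $n\ge0$ such that, with $\delta=r_n$:
\begin{itemize}
\item[(i)] $\frac1{2B}\le\beta\le2B$, $\ 0\le\mu\le3B\delta$ and $\delta\ge d^{2/3}$;
\item[(ii)] $\int_1^R\tr{\vp-\ell}^2\dd x+\sum_{j=0}^nr_j^{3/2}\mathcal E_j(\ell)\lesssim d$, and $\mathcal E_j(\ell)\le(72B)^{-2}$ for $0\le j\le n$;
\item[(iii)] either $\mu\ge\delta$, or $\mu=0$ and $\delta^{3/2}\lesssim d$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $K\ge2$ be a large constant. It is chosen first, and then $d$ is taken so small that in particular $Kd^{2/3}<1$ and $16B\eps\le d^{2/3}$. Up to the last case of Step 4, the implicit constants do not depend on $K$. Put $d_0=d$ and, for $j\ge1$, let $d_j$ be the part of $D_\eps(f)$ due to the collisions in $[r_j,8r_j]^4$. Then $\sum_jd_j\le5d$.

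\emph{Step 1: the first fit.} Apply Lemma \ref{lem:rigid} with a small $\eta$. Then apply Lemma \ref{lem:local} on $I=[1,R]$ to the difference $\psi$ between $\vp$ and the affine function obtained. By \eqref{eq:G2} with $r=1$, we have $Q_I(\psi)\lesssim d$. This yields $\ell_0=\beta_0x+c_0$ with
\begin{equation}\label{eq:first}
\int_1^R\tr{\vp-\ell_0}^2\dd x\lesssim d,\qquad\frac1{2B}\le\beta_0\le2B,\qquad|c_0|\le2B .
\end{equation}

\emph{Step 2: the descent.} We construct $\ell_j=\beta_jx+c_j$ such that
\begin{equation}\label{eq:ind}
\mathcal E_j(\ell_j)\le C_1d_jr_j^{-3/2},\qquad\frac1{4B}\le\beta_j\le4B,\qquad|c_j|\le3Br_j,
\end{equation}
where $C_1=C_1(a,A)$. We stop at the first index $n$ for which $|c_n|>r_n$ or $r_n\le Kd^{2/3}$. Thus $r_j>Kd^{2/3}/2$ for $j\le n$, and
\begin{equation}\label{eq:small}
d\,r_j^{-3/2}\le3K^{-3/2}\qquad(j\le n).
\end{equation}

Suppose that $\ell_0,\dots,\ell_j$ have been constructed and that we have not stopped. Put $I=[1/2,4]$ and $\psi(\xi)=(\vp-\ell_j)(r_j\xi)/r_j$, so that $\int_1^4\tr\psi^2=\mathcal E_j(\ell_j)$. Where $|\psi|\le1$ we have $\vp\le20Br_j$. Since $\Delta\ell_j=0$, scaling and \eqref{eq:G2} give
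\begin{equation}\label{eq:Q}
Q_I(\psi)\le C(B)\,d_{j+1}r_j^{-3/2}.
\end{equation}
For $\xi\in[1/2,1]$ we use $\tr{\psi(\xi)}\le\tr{\Delta\psi}+\tr{\psi_*}+\tr{\psi_y}+\tr{\psi_z}$, and average over the partners in $[1,4]$ at which $|\psi|\le1$. For large $K$ we have $\mathcal E_j(\ell_j)\le1/9$, so \eqref{eq:count1} and \eqref{eq:count2} apply. They give
\[
\int_I\tr\psi^2\lesssim Q_I(\psi)+\mathcal E_j(\ell_j)\lesssim b_j^2r_j^{-3/2},\qquad b_j:=(d_j+d_{j+1})^{1/2}.
\]
By \eqref{eq:small}, this is below $\eta_I$ for large $K$. Let $m$ be given by Lemma \ref{lem:local}, and set $\ell_{j+1}(x)=\ell_j(x)+r_jm(x/r_j)$.

Then $\mathcal E_{j+1}(\ell_{j+1})\le8C_IQ_I(\psi)$. By \eqref{eq:Q}, the first bound in \eqref{eq:ind} holds at level $j+1$ with a constant which depends only on $B$. This constant and \eqref{eq:first} determine $C_1$. Moreover,
\begin{equation}\label{eq:incr}
|\beta_{j+1}-\beta_j|\lesssim b_jr_j^{-3/4},\qquad|c_{j+1}-c_j|\lesssim b_jr_j^{1/4}.
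\end{equation}
By \eqref{eq:small}, $\sum_{i\le j}b_ir_i^{-3/4}\lesssim K^{-3/4}$. Since $|c_j|\le r_j$, the other two bounds in \eqref{eq:ind} also hold at level $j+1$ if $K$ is large.

\emph{Step 3: summation.} Let $\ell^\sharp=\beta_0x+c_n$. By \eqref{eq:incr}, for $j\le n$,
\begin{align*}
r_j^{-1/4}\sup_{U_j}|\ell_j-\ell^\sharp|&\le4r_j^{3/4}|\beta_j-\beta_0|+r_j^{-1/4}|c_j-c_n|\\
&\lesssim\sum_{0\le i<j}2^{-\frac34(j-i)}b_i+\sum_{j\le i<n}2^{-\frac14(i-j)}b_i .
\end{align*}
Since $\sum b_i^2\le10d$, Young's inequality gives $\sum_{j\le n}r_j^{-1/2}\sup_{U_j}|\ell_j-\ell^\sharp|^2\lesssim d$. In particular the constant function $\ell_0-\ell^\sharp$ is $O(\sqrt d)$. Together with \eqref{eq:first} and \eqref{eq:ind}, this yields
\begin{equation}\label{eq:sharp}
\int_1^R\tr{\vp-\ell^\sharp}^2\dd x+\sum_{j=0}^nr_j^{3/2}\mathcal E_j(\ell^\sharp)\lesssim d .
\end{equation}

\emph{Step 4: the sign of the intercept.} If $c_n>r_n$, we take $\ell=\ell^\sharp$. By \eqref{eq:sharp} and \eqref{eq:small}, $\mathcal E_j(\ell)\lesssim K^{-3/2}$. All the claims then hold for large $K$.

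Suppose that $c_n<-r_n$. For $x\in[\frac{r_n}{16B},\frac{r_n}{8B}]\subset I_\eps$ we have $\ell_n(x)\le-r_n/2$. As $\vp$ is positive, $(\vp-\ell_n)(x)\ge r_n/2$. The subset of $U_n$ where $|\vp-\ell_n|>r_n/12$ has measure at most $144\,\mathcal E_n(\ell_n)r_n\le r_n/9$, for large $K$. By \eqref{eq:count2} and \eqref{eq:G2}, we have $\Delta\vp\ge r_n/4$ and $G\gtrsim r_n^{-2}$ on a subset of $T_n(x)$ of measure at least $r_n^2$. Integrating in $x$ gives $d\gtrsim r_n^{3/2}$.

Now fix $K$, and let $c_n\le r_n$. Either $c_n<-r_n$ or $r_n\le Kd^{2/3}$, so in any case $r_n^{3/2}\lesssim d$. We take $\ell=\beta_0x$. Since
\[
\sum_{j\le n}r_j^{-1/2}c_n^2\lesssim r_n^{3/2}\lesssim d,
\]
the left-hand side of \eqref{eq:sharp} with $\ell$ in place of $\ell^\sharp$ is at most $C_2d$, for some $C_2=C_2(a,A)$. Finally, replace $n$ by the largest $j\le n$ such that $C_2d\,r_j^{-3/2}\le(72B)^{-2}$. This index exists for small $d$, and it still satisfies $d\le r_j^{3/2}\lesssim d$.
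\end{proof}

\subsection{The low energies}
In the rest of the section $d$ is small, $\ell$, $n$ and $\delta$ are those of Proposition \ref{prop:scales}, and $h$ is taken relative to $\ell$.

For $j\le n$, call $(y,z)\in T_j(x)$ \emph{good} if $|\vp-\ell|\le r_j/(24B)$ at $x_*$, $y$ and $z$. By Proposition \ref{prop:scales}(ii) and \eqref{eq:count2}, the good pairs have measure at least $r_j^2$. Since $\ell\le11Br_j$ on $[0,4r_j]$, they satisfy $\vp_*,\vp_y,\vp_z\le12Br_j$.

\begin{proposition}\label{prop:middle}
We have $\int_\delta^Rh\sqrt x\dd x\lesssim d$. If $\mu\ge\delta$, then also $\int_\eps^\delta h\sqrt x\dd x\lesssim d$.
\end{proposition}

\begin{proof}
Let $j\le n$ and $r=r_j$, and let $x\in(\eps,4r]$ satisfy $\ell(x)\ge r/(2B)$. For a good pair write $\Delta\vp=(\vp-\ell)(x)+\theta$, so that $|\theta|\le r/(8B)\le\ell(x)/4$. By Lemma \ref{lem:point},
\[
h(x)\lesssim\frac{\tr{\vp-\ell}^2}{r\tr\vp},\qquad r^2G\gtrsim\frac{\tr{\Delta\vp}^2}{r\tr\vp}.
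\]
If $\vp(x)\le\ell(x)/2$, then $|\Delta\vp|\ge|\vp-\ell|/2$, and so $h\lesssim r^2G$. Otherwise $\tr\vp\gtrsim r$, and so $h\lesssim r^2G+\theta^2/r^2$. Averaging over the good pairs and using \eqref{eq:count1}, we obtain
\begin{equation}\label{eq:onepoint}
h(x)\lesssim\iint_{T_j(x)}G\dd y\dd z+\mathcal E_j(\ell).
\end{equation}
On $T_j(x)$ we have $\sqrt x\le2w$. The bound \eqref{eq:onepoint} applies to every $x\in U_j$, and the $U_j$ have bounded overlap. Hence
\[
\int_\delta^4h\sqrt x\dd x\lesssim D_\eps(f)+\sum_{j\le n}r_j^{3/2}\mathcal E_j(\ell)\lesssim d .
\]
If $\mu\ge\delta$, then \eqref{eq:onepoint} with $j=n$ applies to every $x\in(\eps,\delta]$ too. This gives the second claim.

For $x\in[1,R]$ we repeat the argument with $r=1$ and with partners in $[1,R]$. Since $\int_1^R\tr{\vp-\ell}^2\lesssim d$ is small, \eqref{eq:nu} shows that the good pairs have measure at least one. The result is $\int_1^Rh\sqrt x\dd x\lesssim D_\eps(f)+\int_1^R\tr{\vp-\ell}^2\lesssim d$.
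\end{proof}

There remains the region below $\delta$ when $\mu=0$. It may contain a mass of order one, and we have to show that this mass carries little energy.

\begin{proposition}[The condensate region]\label{prop:low}
If $\mu=0$, then $\int_\eps^\delta h\sqrt x\dd x\lesssim d$.
\end{proposition}

\begin{proof}
Here $d\le\delta^{3/2}\lesssim d$. By the first bound in \eqref{eq:h1}, for $\eps<x\le\delta$,
\begin{equation}\label{eq:hlow}
h\lesssim xf+1+\log\frac\delta x+\frac{\tr\vp}\delta\,1_{\vp>48B\delta}.
\end{equation}
The two middle terms contribute $O(\delta^{3/2})$. If $\vp(x)>48B\delta$, then $\Delta\vp\ge\vp(x)/2$ for the good pairs in $T_n(x)$. So \eqref{eq:G2} gives $\tr\vp/\delta\lesssim\iint_{T_n(x)}G\dd y\dd z$, and the last term contributes $O(d)$. It remains to prove
\begin{equation}\label{eq:energy}
\int_\eps^\delta x^{3/2}f\dd x\lesssim\delta^{3/2}+\eps .
\end{equation}

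Let $\Lambda\ge64B$ be a constant to be chosen, and consider the set of overpopulated energies
\[
X=\Big\{x\in(\eps,4\delta]:\ \vp(x)\le\frac{x^2}{\Lambda\delta}\Big\}.
\]
Outside $X$ we have $f\le1/\vp\le\Lambda\delta/x^2$, which contributes at most $2\Lambda\delta^{3/2}$ to \eqref{eq:energy}. On $X$ we have $\vp\le\delta/(4B)\le1/4$, and hence $f\ge1/(2\vp)$. On $X\cap U_n$ we have $\ell-\vp\ge\delta/(4B)$, so that
\begin{equation}\label{eq:XU}
|X\cap U_n|\le(4B)^2\mathcal E_n(\ell)\,\delta<\delta/20 .
\end{equation}

For $\rho>0$ put $V_\rho=[\rho,1.1\rho]$ and $m(\rho)=\int_{X\cap V_\rho}f\dd x$. Let $10\eps\le\rho<\delta$ and $\rho'=1.7\rho$, and consider the collisions with
\[
y,z\in X\cap V_\rho,\qquad x\in V_{\rho'}\setminus X .
\]
For them $x_*\in[0.13\rho,0.5\rho]\subset I_\eps$ and
\[
\vp_y+\vp_z\le\frac{2.42\,\rho^2}{\Lambda\delta}\le\frac78\cdot\frac{2.89\,\rho^2}{\Lambda\delta}\le\frac78\,\vp(x).
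\]
Hence $\Delta\vp\ge(\vp+\vp_*)/8$ and $\tr{\Delta\vp}^2\ge\tr\vp\tr{\vp_*}/64$. By \eqref{eq:G1}, $G$ is at least a numerical multiple of $f_yf_z$. Thus, with a numerical constant $c>0$,
\begin{equation}\label{eq:up}
c\sqrt\rho\;m(\rho)^2\,|V_{\rho'}\setminus X|\le d\le\delta^{3/2}.
\end{equation}

We claim that, if $(\Lambda/60)^2>20/c$, then
\begin{equation}\label{eq:claim}
\rho^{3/2}m(\rho)^2\le\frac{20}c\,\delta^{3/2}\qquad\text{for }10\eps\le\rho<\delta .
\end{equation}
Suppose that this fails at $\rho$. By \eqref{eq:up}, $|V_{\rho'}\setminus X|\le\rho/20$, and so $|X\cap V_{\rho'}|\ge\rho'/20$. If $\rho'\ge\delta$, then $V_{\rho'}\subset U_n$, in contradiction with \eqref{eq:XU}. If $\rho'<\delta$, we use that $f\ge\Lambda\delta/(3\rho'^2)$ on $X\cap V_{\rho'}$. This gives $m(\rho')\ge\Lambda\delta/(60\rho')$, hence
\[
\rho'^{3/2}m(\rho')^2\ge(\Lambda/60)^2\delta^{3/2}.
\]
So \eqref{eq:claim} fails at $\rho'$ as well. After finitely many steps we reach the case $\rho'\ge\delta$, and the claim is proved.

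By \eqref{eq:claim}, $\int_{X\cap V_\rho}x^{3/2}f\dd x\lesssim\rho^{3/4}\delta^{3/4}$. We sum over the values $\rho=1.1^{-i}\delta\ge10\eps$, $i\ge1$, whose windows cover $(11\eps,\delta]$. The sum is $O(\delta^{3/2})$. The energy below $11\eps$ is at most $11A\eps$, and \eqref{eq:energy} follows.
\end{proof}

We can now assemble the estimates.

\begin{proof}[Proof of Theorem \ref{th:EEPeps}]
It suffices to show that $H(f)\lesssim d$ for every positive $d\ge D_\eps(f)+\eps$. If $d$ is not small, this follows from \eqref{eq:Hbound}. If $d$ is small, let $\ell$ be given by Proposition \ref{prop:scales}. Propositions \ref{prop:middle} and \ref{prop:low} show that $\int_\eps^Rh\sqrt x\dd x\lesssim d$. Since $\mathcal E_0(\ell)\le1/2$, Proposition \ref{prop:high} applies and extends this bound to $I_\eps$. Outside $I_\eps$ we have $f=0$ and $h\le-\log(1-e^{-x/(2B)})$, which contributes $O(\eps)$. We conclude by \eqref{eq:var}.
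\end{proof}

\section{Exponential relaxation}\label{sec:conv}

We first show that mass does not stay at small positive energies. The monotonicity statement below is known, see \cite{Lu13,CL19}. The estimate \eqref{eq:shell} is a time-averaged form of the one-scale estimate of Luo and Liu \cite{LL26}. We include the proof, which is short for hard spheres.

\begin{lemma}\label{lem:atom}
Let $(F_t)$ be a conservative solution and $c_0=\sqrt{NE}$. Then $e^{c_0t}F_t(\{0\})$ is nondecreasing. If moreover \eqref{eq:bulk} holds for $t\ge1$, then, for small $\rho$ and all $t\ge3$,
\begin{equation}\label{eq:shell}
\int_{t-1}^tF_s((0,\rho])^2\dd s\le C\rho\log^2(1/\rho).
\end{equation}
The constant $C$ and the range of $\rho$ depend only on $p,q,\kappa$ and on upper bounds for $N$ and $E$.
\end{lemma}

\begin{proof}
Let $\chi(x)=e^{-x/r}$ and $Y(t)=\int\chi\dd F_t$. Consider $\mathcal J[\chi](y,z)$ with $y\le z$. For $x\in[y,z]$ we have $\mathcal K[\chi]\sqrt x=\Delta\chi/\sqrt z\ge-\chi(y)/\sqrt z$, so these $x$ contribute at least $-\frac12\sqrt z\,\chi(y)$. For the other $x$, convexity gives $\Delta\chi\ge0$. The cubic term is nonnegative by Lemma \ref{lem:convex}. Therefore
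\begin{equation}\label{eq:Y}
Y'+c_0Y\ge\iiint\mathcal K^s[\chi]\dd F_t^{\otimes3}\ge0 .
\end{equation}
Letting $r\to0$ proves the first statement.

Now let $r\le p/4$. If $y,z\in[p,q]$ and $x\le r$, then $w=\sqrt x$ and $\Delta\chi\ge e^{-1}-2e^{-4}>0$. Keeping these collisions in $\mathcal J$ gives $Y'+c_0Y\gtrsim r^{3/2}$ for $t\ge1$. Hence
\begin{equation}\label{eq:seed}
r^{3/2}\lesssim Y(t)\le N\qquad(t\ge2).
\end{equation}

Given a small $\rho$, take $k=\lceil4\log(1/\rho)\rceil$ and $r=\rho/k$. Divide $(\rho,2\rho]$ into $k$ intervals $P_i$ of length $r$. If $x\le\rho$, and $y\le z$ lie in the same $P_i$, then \eqref{eq:Ks} gives
\[
6\rho\,\mathcal K^s[\chi]\ge\chi(x+z-y)-2\chi(z)\ge e^{-1}\chi(x)-2e^{-k}.
\]
The integral of the right-hand side over $x\in[0,\rho]$, with respect to $F_t$, is at least $e^{-1}Y-3Ne^{-k}$. Since $e^{-k}\le\rho^4$, this exceeds $Y/4$ by \eqref{eq:seed}. So \eqref{eq:Y} and the Cauchy--Schwarz inequality give, for $t\ge2$,
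\[
(\log Y)'+c_0\ge\frac1{48\rho}\sum_{i=1}^kF_t(P_i)^2\ge\frac{F_t((\rho,2\rho])^2}{48k\rho}.
\]
We integrate over $[t-1,t]$ and use \eqref{eq:seed} once more. This gives $\int_{t-1}^tF_s((\rho,2\rho])^2\dd s\lesssim\rho\log^2(1/\rho)$. Summing over dyadic shells by Minkowski's inequality proves \eqref{eq:shell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{cor:cond}]
Let $(F_t)$ be any limit given by Proposition \ref{prop:limit}.

\emph{Step 1: the entropy.} By Proposition \ref{prop:moments}, $f_t^\eps\in\mathcal A_\eps(a,A)$ for $t\ge1$ and small $\eps$, with $a$ and $A$ locally uniform in $(N,E)$. The limit $F_t$ then satisfies \eqref{eq:class} and \eqref{eq:bulk} for $t\ge1$. By \eqref{eq:Hthm} and Theorem \ref{th:EEPeps},
\[
\frac{\rm d}{{\rm d}t}H(f_t^\eps)\le-\lambda H(f_t^\eps)+\eps\qquad(t\ge1).
\]
With \eqref{eq:Hbound}, we get $H(f_t^\eps)\lesssim e^{-\lambda t}+\eps$ for all $t\ge0$.

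The number $S(F_\be)$ is the maximum of a concave functional at given $(N,E)$. It is therefore concave, hence continuous, in $(N,E)\in(0,\infty)^2$. Furthermore, $S$ is upper semicontinuous along narrowly convergent sequences of densities with bounded mass and energy, see \cite[Sections 1 and 3]{CL19} and \cite{DT84}. Hence $H(F_t)\lesssim e^{-\lambda t}$.

\emph{Step 2: the positive energies.} Let $\ell=\beta_\be x+\mu_\be$. The inequality $\log u\ge1-1/u$ shows that $|s'(\tau)-s'(f_\ell)|\ge|\tau-f_\ell|/\big(\max(\tau,f_\ell)(1+f_\ell)\big)$. Integrating between $f_\ell$ and $f$ gives
\[
h\ge\frac{(f-f_\ell)^2}{2(f+f_\ell)(1+f_\ell)}.
\]
We combine this with the equality case of \eqref{eq:var}, the bound $xf_\ell\le1/\beta_\be$ and the Cauchy--Schwarz inequality, as in \cite[Lemma 2.1]{CL19}. For $t\ge1$ we find
\begin{equation}\label{eq:semi}
\int x\dd|F_t-F_\be|\le\frac{H(F_t)}{\beta_\be}+\Big(2H(F_t)\int\Big(x^2+\frac x{\beta_\be}\Big)\dd(F_t+F_\be)\Big)^{1/2}\lesssim e^{-\lambda t/2}.
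\end{equation}

\emph{Step 3: the condensate.} We may assume that $t$ is large. Put $\rho=e^{-\lambda t/3}$. By \eqref{eq:semi},
\begin{equation}\label{eq:out}
|F_s-F_\be|((\rho,\infty))\lesssim\sqrt\rho\qquad\text{for }s\in[t-1,t].
\end{equation}
Also $F_\be((0,\rho])\le2\sqrt\rho/\beta_\be$. Conservation of mass then gives
\begin{equation}\label{eq:in}
\big|F_s([0,\rho])-N_c\big|\lesssim\sqrt\rho\qquad\text{for }s\in[t-1,t].
\end{equation}
Let $\omega=\rho^{1/3}\log(1/\rho)$. By \eqref{eq:shell}, there is $s\in[t-\rho^{1/3},t]$ with $F_s((0,\rho])\lesssim\omega$. By \eqref{eq:in} and the monotonicity in Lemma \ref{lem:atom},
\[
F_t(\{0\})\ge e^{-c_0\rho^{1/3}}F_s(\{0\})\ge N_c-C\omega .
\]
Comparing with \eqref{eq:in} at time $t$, we obtain $|F_t(\{0\})-N_c|+F_t((0,\rho])\lesssim\omega$. Together with \eqref{eq:semi} and \eqref{eq:out}, this gives
\[
\int(1+x)\dd|F_t-F_\be|\lesssim\omega\lesssim e^{-\lambda t/10}.
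\]
This proves Theorem \ref{th:main}. Corollary \ref{cor:cond} follows because the left-hand side dominates $|F_t(\{0\})-N_c|$.
\end{proof}

\begin{thebibliography}{ACGM13}

\bibitem[ACGM13]{ACGM13} R. Alonso, J. A. Ca\~nizo, I. Gamba and C. Mouhot, \emph{A new approach to the creation and propagation of exponential moments in the Boltzmann equation}, Comm. Partial Differential Equations 38 (2013), 155--169.

\bibitem[BC99]{BC99} A. V. Bobylev and C. Cercignani, \emph{On the rate of entropy production for the Boltzmann equation}, J. Stat. Phys. 94 (1999), 603--618.

\bibitem[Bor23]{Bor23} T. Borsoni, \emph{Extending Cercignani's conjecture results from Boltzmann to Boltzmann--Fermi--Dirac equation}, arXiv:2304.11956.

\bibitem[CL19]{CL19} S. Cai and X. Lu, \emph{The spatially homogeneous Boltzmann equation for Bose--Einstein particles: rate of strong convergence to equilibrium}, J. Stat. Phys. 175 (2019), 289--350; arXiv:1808.04038.

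\bibitem[CL25]{CL25} S. Cai and X. Lu, \emph{Convergence and non-convergence to Bose--Einstein condensation}, arXiv:2501.10073.

\bibitem[DT84]{DT84} F. Demengel and R. Temam, \emph{Convex functions of a measure and applications}, Indiana Univ. Math. J. 33 (1984), 673--709.

\bibitem[DMV11]{DMV11} L. Desvillettes, C. Mouhot and C. Villani, \emph{Celebrating Cercignani's conjecture for the Boltzmann equation}, Kinet. Relat. Models 4 (2011), 277--294.

\bibitem[EM26]{EM26} M. Escobedo and A. Menegaki, \emph{Global well-posedness near Rayleigh--Jeans equilibria for the cubic NLS wave kinetic equation}, arXiv:2608.19483.

\bibitem[EV15]{EV15} M. Escobedo and J. J. L. Vel\'azquez, \emph{Finite time blow-up and condensation for the bosonic Nordheim equation}, Invent. Math. 200 (2015), 761--847.

\bibitem[Lio94]{Lio94} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications. I}, J. Math. Kyoto Univ. 34 (1994), 391--427.

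\bibitem[Lu04]{Lu04} X. Lu, \emph{On isotropic distributional solutions to the Boltzmann equation for Bose--Einstein particles}, J. Stat. Phys. 116 (2004), 1597--1649.

\bibitem[Lu05]{Lu05} X. Lu, \emph{The Boltzmann equation for Bose--Einstein particles: velocity concentration and convergence to equilibrium}, J. Stat. Phys. 119 (2005), 1027--1067.

\bibitem[Lu13]{Lu13} X. Lu, \emph{The Boltzmann equation for Bose--Einstein particles: condensation in finite time}, J. Stat. Phys. 150 (2013), 1138--1176.

\bibitem[LL26]{LL26} S. Luo and J.-G. Liu, \emph{Bose--Einstein condensation without an initial low-energy concentration assumption}, arXiv:2609.01436.

\bibitem[Mou06]{Mou06} C. Mouhot, \emph{Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials}, Comm. Math. Phys. 261 (2006), 629--672.

\bibitem[Nor28]{Nor28} L. W. Nordheim, \emph{On the kinetic method in the new statistics and its application in the electron theory of conductivity}, Proc. Roy. Soc. London A 119 (1928), 689--698.

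\bibitem[OW22]{OW22} Z. Ouyang and L. Wu, \emph{On the quantum Boltzmann equation near Maxwellian and vacuum}, J. Differential Equations 316 (2022), 471--551.

\bibitem[Spo10]{Spo10} H. Spohn, \emph{Kinetics of the Bose--Einstein condensation}, Physica D 239 (2010), 627--634.

\bibitem[UU33]{UU33} E. A. Uehling and G. E. Uhlenbeck, \emph{Transport phenomena in Einstein--Bose and Fermi--Dirac gases. I}, Phys. Rev. 43 (1933), 552--561.

\bibitem[Vil03]{Vil03} C. Villani, \emph{Cercignani's conjecture is sometimes true and always almost true}, Comm. Math. Phys. 234 (2003), 455--490.

\end{thebibliography}

\end{document}
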